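\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\title[Type II blowup without symmetry]{Quantization and stability of type II blowup for the energy supercritical harmonic heat flow without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the harmonic heat flow from $\R^d$ into $\Sb^n$, $n\ge d\ge 8$, at a singular point where one tangent flow is the equator map $x/|x|$. No symmetry is assumed. We prove that the solution concentrates exactly one bubble, that this bubble is the corotational harmonic map $Q$, and that its scale satisfies
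$$\lambda(t)\sim c\,(T-t)^{\ell/\gamma},\qquad \ell\in\mathbb N^*,\quad \gamma=\gamma(d)\in(1,2),$$
unless it vanishes to infinite order. For $n=d$ the regime $\ell=1$ is stable under all small perturbations of the data. This applies to the solutions of Ghoul, Ibrahim and Nguyen. For one-point blowup, all the other regimes, including infinite order, occur only for a meagre set of data. The main new tool is a virial inequality, twisted by rotations of the target, which is coercive without any smallness inside the bubble.
\end{abstract}
\maketitle

\section{Introduction.}

The harmonic heat flow from $\R^d$ into the unit sphere $\Sb^n$ is the system
\begin{equation}\label{eq:hf}
\partial_tu=\Delta u+|\nabla u|^2u .
\end{equation}
It is energy supercritical for $d\ge3$. We take $n\ge d$ and write $\R^{n+1}=\R^d\oplus\R^m$ with $m=n+1-d$. We set $r=|x|$ and $\omega=x/r$.

Precise descriptions of isolated singularities are mostly limited to $n=d$ and to corotational maps $u=(\omega\sin h,\cos h)$, for which
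\begin{equation}\label{eq:corot}
\partial_th=\partial_r^2h+\frac{d-1}{r}\partial_rh-\frac{d-1}{2r^2}\sin 2h .
\end{equation}
For $3\le d\le6$ this equation has self-similar blowup solutions \cite{Fan}, and stable ones are known \cite{BDS,AKS}. For $d\ge7$ it has none \cite{BW}. The relevant objects are then the \emph{equator map} $U(x)=(\omega,0)$, which minimizes the energy in these dimensions \cite{JK}, and the stationary solution $Q$ of \eqref{eq:corot} with $Q(0)=0$, $Q'(0)=1$. As $r\to\infty$,
$$\frac\pi2-Q(r)\sim a_0r^{-\gamma},\qquad a_0>0,\qquad \gamma=\frac12\Big(d-2-\sqrt{d^2-8d+8}\Big).$$
After formal work of Biernat \cite{B}, Biernat and Seki \cite{BS} constructed solutions of \eqref{eq:corot} concentrating at the scales $(T-t)^{\ell/\gamma}$, $2\ell>\gamma$. Ghoul, Ibrahim and Nguyen \cite{GIN}, building on the method of \cite{RS}, obtained the sharp description $h\approx Q(r/\lambda(t))$, $\lambda(t)\sim c(T-t)^{\ell/\gamma}$. They also proved that the case $\ell=1$, which requires $d\ge8$, is stable \emph{among corotational maps}. The logarithmic regime in dimension $7$ is treated in \cite{G}.

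This leaves two questions about the full system \eqref{eq:hf}. Does the stable regime survive when the symmetry is broken? And are the profile $Q$ and the quantized rates forced by the equation, or are they features of the ansatz and of prepared data? We address both for $d\ge8$.

For $a\in\R^m\setminus\{0\}$ define the harmonic maps
$$Q_a(x)=\Big(\omega\sin Q\big(\tfrac r{\lambda(a)}\big),\ \frac a{|a|}\cos Q\big(\tfrac r{\lambda(a)}\big)\Big),\qquad \lambda(a)=\Big(\frac{|a|}{a_0}\Big)^{1/\gamma},$$
and set $Q_0=U$, $\lambda(0)=0$. Thus $Q_a\approx U+ar^{-\gamma}$ at infinity. For $X=(x_0,t_0)$ let
$$P_\rho(X)=B_\rho(x_0)\times(t_0-\rho^2,t_0),\qquad \|v\|_{\rho,X}^2=\rho^{-d}\iint_{P_\rho(X)}\big(|\nabla v|^2+\rho^{-2}|v|^2\big).$$
A \emph{solution} is always smooth and $\Sb^n$-valued. A point is \emph{singular} if $\nabla u$ is unbounded near it.

\begin{theorem}[Profile and quantization]\label{thm:1}
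Let $n\ge d\ge8$. There are $\ep_0,\mu>0$ with the following property. Let $u$ be a solution in $P_1(0,T)$ such that $\|u-U\|_{1,(0,T)}\le\ep_0$ and $\nabla u$ is unbounded in $P_{1/2}(0,T)$. Then $u$ has exactly one singular point $(x_0,T)$ with $|x_0|\le\frac12$, and there is $R\in SO(n+1)$ such that
\begin{equation}\label{eq:tangent}
\|u-RU(\cdot-x_0)\|_{\rho,(x_0,T)}=O(\rho^\mu).
\end{equation}
There are $\xi(t)\to x_0$ and $a(t)\in\R^m\setminus\{0\}$ such that, with $\lambda(t)=\lambda(a(t))$,
\begin{equation}\label{eq:profile}
u=RQ_{a(t)}(x-\xi(t))+\mathrm{err},\qquad |\mathrm{err}|+\big(|x-\xi(t)|+\lambda(t)\big)|\nabla\,\mathrm{err}|\to0
\end{equation}
as $(x,t)\to(x_0,T)$. Moreover, one of the following holds.
\begin{itemize}
\item[$(i)$] There are an integer $\ell\ge1$ and $c\in\R^m\setminus\{0\}$ such that $a(t)=(c+o(1))(T-t)^\ell$. In particular,
$$\lambda(t)=\big(\lambda(c)+o(1)\big)(T-t)^{\ell/\gamma}.$$
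The path $\xi(t)$ can be taken to be a polynomial.
\item[$(ii)$] $\lambda(t)=O((T-t)^N)$ for every $N$. In this case we set $\ell=\infty$.
\end{itemize}
\end{theorem}

We call a point $(x_0,T)$ \emph{equatorial} if $\liminf_{\rho\to0}\|u-RU(\cdot-x_0)\|_{\rho,(x_0,T)}=0$ for some $R$. This means that one tangent flow is an equator map, with no loss of energy. After a rescaling, Theorem \ref{thm:1} applies at every such point, and we call $\ell$ its \emph{order}.

Consider now the Cauchy problem with data in the complete metric space $\mathcal X=W^{2,\infty}(\R^d;\Sb^n)$, and let $T(u_0)$ be the lifespan. Let $\Ec_\ell\subset\mathcal X$ be the set of data for which $T<\infty$, there is an equatorial point $(x_0,T)$ of order $\ell$, and $\nabla u$ is bounded on $\{|x-x_0|\ge\rho\}\times[0,T)$ for every $\rho>0$. Let $\Ec=\bigcup_{1\le\ell\le\infty}\Ec_\ell$.

\begin{theorem}[Stability and genericity]\label{thm:2}
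Let $n\ge d\ge8$.
\begin{itemize}
\item[$(i)$] For $u_0\in\Ec$ there is $\tau>0$ such that every $u_0'\in\mathcal X$ close to $u_0$ with $T(u_0')<T(u_0)+\tau$ belongs to $\Ec$.
\item[$(ii)$] If $n=d$, then $\Ec_1$ is open, and $T$, $x_0$, $|c|$ are continuous on $\Ec_1$.
\item[$(iii)$] If $n=d$, then $\Ec\setminus\Ec_1$ is meagre. If $n>d$, then $\Ec$ is meagre.
\item[$(iv)$] The solutions of \cite{GIN} with rate $(T-t)^{\ell/\gamma}$ belong to $\Ec_\ell$ at positive times.
\end{itemize}
\end{theorem}

Hence the stable blowup of \cite{GIN} is stable for the full system. A generic small perturbation of any solution in that family either stays smooth for a definite time beyond $T$, or blows up at the rate $(T-t)^{1/\gamma}$. The proof also gives a Liouville theorem.

\begin{corollary}\label{cor:liouville}
Let $n\ge d\ge8$. A solution on $\R^d\times(-\infty,0)$ with $\liminf_{\rho\to\infty}\|u-U\|_{\rho,(0,0)}=0$ is stationary, and equals $Q_a(\cdot-\xi)$ for some $\xi$ and $a\ne0$.
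\end{corollary}

\begin{remark}[What is not proved]
We do not exclude $\ell=\infty$; we show that it is nongeneric. Dimension $7$ is not covered, because $\gamma=2$ there and an additional neutral mode appears. Some hypothesis on the tangent flow is necessary, since a singular solution in fewer variables also solves \eqref{eq:hf}.
\end{remark}

\begin{remark}[Related results]
For $\partial_tu=\Delta u+|u|^{p-1}u$, the analogous rates were found in \cite{HV}. Their classification \cite{Ma,Mi} concerns radial solutions and uses intersection arguments. Nonradial examples were constructed by Collot \cite{C}, and nonsymmetric blowup for \eqref{eq:hf} with $d=2$ was constructed in \cite{DPW}. For mean curvature flow near minimal cones, see \cite{FH} on uniqueness of tangent flows and \cite{P} on one-sided ancient flows. Corollary \ref{cor:liouville} is an analogue of the theorem of Simon and Solomon \cite{SS}. We know of no earlier result on the stability or the classification of these singularities of \eqref{eq:hf} outside a symmetry class.
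\end{remark}

\noindent\textbf{Notation.} We omit $X$ when $X=(0,0)$. We write $v^\rho(x,t)=v(\rho x,\rho^2t)$, so that $\|v^\rho\|_1=\|v\|_\rho$, and
$$\Lambda=x\cdot\nabla,\qquad V=|\nabla U|^2=\frac{d-1}{r^2},\qquad e(v)=|\nabla v|^2+\frac{|v|^2}{r^2}.$$
The function $\chi_\theta$ is a standard radial cutoff, equal to $1$ on $B_\theta$ and supported in $B_{2\theta}$. Since $d\ge8$, we have $1<\gamma<2$ and $(d-2)^2/4\ge d+1$. Hardy's inequality therefore gives
\begin{equation}\label{eq:hardy}
(d+1)\int\frac{|z|^2}{|x-\zeta|^2}\le\int|\nabla z|^2,\qquad z\in H^1(\R^d),\ \zeta\in\R^d .
\end{equation}
In particular $\iint_{P_1}e(v)$ is comparable to $\|v\|_1^2$.

\medskip
\noindent\textbf{Strategy of the proof.}

$(i)$ \emph{Linearization.} The hypothesis gives no pointwise information near the origin, and \eqref{eq:hf} has no comparison principle. We use instead that the nonlinearity is normal to the sphere. Let $A$ be the infinitesimal rotation with $AQ_a=\Lambda Q_a$. The multiplier $\Lambda u-Au$ is tangent at $u$ and \emph{linear} in $u-Q_a$. It gives an exactly quadratic virial identity, which turns out to be coercive. As a result, $u-Q_a$ is close to a solution of the equation linearized at $U$. For the general idea of deriving uniqueness from transformations of both domain and target, see \cite{R}.

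$(ii)$ \emph{One bubble.} The nondecaying linear modes are exactly the tangent vectors to the family $RQ_a(\cdot-\xi)$. Iterating over scales, we show that $u$ is close to one member of this family down to the scale of its core. This iteration is adapted from the work of Edelen and Spolaor \cite{ES} on minimal surfaces; the virial inequality replaces their barriers.

$(iii)$ \emph{Quantization.} The rate is carried by the mode $(T-t)^\ell r^{-\gamma}$. Without symmetry this mode can be hidden under much larger nonradial modes and under the motion of the center. We absorb those, to any order, into approximate solutions with a moving point singularity. The first mode that cannot be absorbed is then followed from the scale $\sqrt{T-t}$ to the core.

$(iv)$ \emph{Perturbations.} If $m=1$ and $\ell=1$, the parameter $a(t)$ must change sign, and this forces a singularity. The other regimes are shown to be nongeneric by counting blowup times in a family of data. High order expansions and such separation arguments are familiar from generic regularity theory \cite{FRS,CMS}.

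\medskip
Section \ref{sec:2} describes the bubbles, the linearized equation and the approximate solutions. Section \ref{sec:3} proves Theorem \ref{thm:1} and Corollary \ref{cor:liouville} from one technical result, Proposition \ref{prop:lin}, which is established in Section \ref{sec:4}. Theorem \ref{thm:2} is proved in Section \ref{sec:5}. The appendices contain the coercivity computation and the linear estimates.

\section{Stationary maps and approximate singular solutions.}\label{sec:2}

\subsection{The family of bubbles.}
By \cite[Lemma 2.1]{GIN}, $Q$ is smooth and odd at $0$, $0<Q<\frac\pi2$ and $\Lambda Q>0$ for $r>0$, and $\Lambda Q\sim\gamma a_0r^{-\gamma}$ at infinity. For $a\ne0$ write $\hat a=a/|a|$, and let $\mathsf s,\mathsf c,\phi$ denote $\sin Q,\cos Q,\Lambda Q$ evaluated at $r/\lambda(a)$. The equation for $Q$ reads
\begin{equation}\label{eq:ode}
\Lambda\phi=(d-1)\mathsf s\mathsf c-(d-2)\phi .
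\end{equation}
At the maximum of $\phi$ this gives $(d-2)\phi\le\frac{d-1}2$. Hence
\begin{equation}\label{eq:phi}
\phi^2\le\tfrac12,\qquad|\Lambda\phi|\le\tfrac{d-1}2 .
\end{equation}

\begin{lemma}[Properties of $Q_a$]\label{lem:Q}
$(i)$ $r^2|\nabla Q_a|^2\le d-\frac12$ and $|\nabla^kQ_a|\le C_k(r+\lambda(a))^{-k}$.

$(ii)$ The map $(R,\xi,a)\mapsto RQ_a(\cdot-\xi)$ is $C^1$ with values in $H^1_{loc}$. Its differential at $(I,0,0)$ is $(\Omega,\xi,b)\mapsto\Omega U-\xi\cdot\nabla U+br^{-\gamma}$.

$(iii)$ If $b\ne0$ and $Q_{a_k}(\cdot-\xi_k)\to Q_b$ locally uniformly, then $(a_k,\xi_k)\to(b,0)$.
\end{lemma}

\begin{proof}
Part $(i)$ follows from $r^2|\nabla Q_a|^2=\phi^2+(d-1)\mathsf s^2$, \eqref{eq:ode} and \eqref{eq:phi}. For $a\neq0$, the derivative of $Q_a$ in the direction $b=b_\parallel\hat a+b_\perp$ is
$$\frac{b_\parallel\phi}{\gamma|a|}(\mathsf s\,\hat a-\mathsf c\,\omega)+\frac{\mathsf c}{|a|}b_\perp .$$
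It is bounded by $C|b|r^{-\gamma}$, its gradient is bounded by $C|b|r^{-\gamma-1}$, and it tends to $br^{-\gamma}$ in $C^1_{loc}(\R^d\setminus\{0\})$ as $a\to0$. Dominated convergence gives $(ii)$; for the $\xi$ derivative we use $(i)$. In $(iii)$ the parameters are bounded, since otherwise $(i)$ would make the limit constant. Any limit point satisfies $Q_a(\cdot-\xi)=Q_b$, so it is $(b,0)$.
\end{proof}

\subsection{The linearized operator at the equator map.}
Let $\Pi$ be the orthogonal projection onto $U^\perp$. A \emph{section} is a map $z$ with $z\cdot U=0$. On sections, the linearized operator is
$$\Ls z=\Pi\Delta z+Vz=\partial_r^2z+\frac{d-1}r\partial_rz-\frac{\mathcal Sz}{r^2}.$$
The form $\int(|\nabla z|^2-V|z|^2)$ of $-\Ls$ is coercive by \eqref{eq:hardy}. A \emph{Jacobi field} is a section in $L^2_tH^1_x$ which solves $\partial_tJ=\Ls J$ weakly. It suffices to check this away from $x=0$, since a point has zero capacity.

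We have $U^\perp=T\Sb^{d-1}\oplus\R^m$. On the second factor $\mathcal S=-\Delta_{\Sb^{d-1}}-(d-1)$. On the first, $\mathcal S=\Delta_H-2(d-2)$, where $\Delta_H$ is the Hodge Laplacian on $1$-forms. The eigenvalues of $\Delta_H$ are $k(k+d-2)$ on exact forms and $(k+1)(k+d-3)$ on coexact forms, $k\ge1$ \cite{IT}. Let $Y_i$ be an orthonormal eigenbasis of $\mathcal S$, and write the eigenvalues as $\alpha_i(\alpha_i+d-2)$ with $\alpha_i>-\frac{d-2}2$. The fields $r^{\alpha_i}Y_i$ with $\alpha_i\le0$ then span exactly the following:
\begin{equation}\label{eq:low}
br^{-\gamma}\ \ (\alpha_i=-\gamma),\qquad \xi\cdot\nabla U\ \ (\alpha_i=-1),\qquad \Omega U\ \ (\alpha_i=0),
\end{equation}
where $b\in\R^m$, $\xi\in\R^d$, $\Omega\in\mathfrak{so}(n+1)$.

The section $r^{\alpha_i}g(r,t)Y_i$ solves the linearized equation if and only if $g$ solves the radial heat equation in dimension $d+2\alpha_i$. The radial heat polynomials give Jacobi fields
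$$H_{ij}=r^{\alpha_i}\Big((-t)^j+\sum_{k=1}^j\kappa_{ijk}\,t^{j-k}r^{2k}\Big)Y_i,\qquad j\ge0,$$
which are parabolically homogeneous of \emph{degree} $\alpha_i+2j$. The set $\Sigma$ of degrees is discrete, with finite multiplicities. Since $\gamma<2$, the only fields of degree $\le0$ are those in \eqref{eq:low}. We write the fields with $\alpha_i=-\gamma$ and $j=\ell$ as $c\psi_\ell$, where $c\in\R^m$ and $\psi_\ell=r^{-\gamma}((-t)^\ell+\cdots)$.

\begin{lemma}[Expansion of Jacobi fields]\label{lem:J}
Let $J$ be a Jacobi field in $P_1$ with $\|J\|_1\le1$.

$(i)$ $\int_{-1/2}^0\int_{B_\theta}e(J)\le C\theta^2$ for $\theta\le1$. The set of such $J$ is compact for $\|\cdot\|_{1/2}$.

$(ii)$ There are coefficients $|c_{ij}|\le C_{ij}$, depending linearly on the germ of $J$ at $(0,0)$, such that for every $\sigma$ the sum $\Tc_\sigma J=\sum_{\alpha_i+2j<\sigma}c_{ij}H_{ij}$ satisfies $\|J-\Tc_\sigma J\|_\rho\le C_\sigma\rho^\sigma$ for $\rho\le1$.

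$(iii)$ Let $b_J(t_0)r^{-\gamma}$ be the term of degree $-\gamma$ in the expansion at $(0,t_0)$. Then $b_J$ is smooth on $(-1,0]$.
\end{lemma}
The proof is in Appendix \ref{app:B}.

\subsection{Tame and conical maps.}
We compare solutions with $\Sb^n$-valued maps $W$ such that $\partial_tW,\nabla^2W\in L^2_{loc}$. The \emph{error} of $W$ is $f_W=\partial_tW-\Delta W-|\nabla W|^2W$.

\begin{definition}
$W$ is \emph{tame} in a cylinder if for each time there is $\zeta(t)\in\R^d$ such that $|\nabla W|^2\le d\,|x-\zeta(t)|^{-2}$. It is \emph{$\eta$-conical} if $\|W-U\|_1\le\eta$ and $|W-U|+|\nabla(W-U)|\le\eta$ on $P_1\cap\{r\ge\eta\}$.
\end{definition}

We use Struwe's $\ep$-regularity theorem in its local form \cite{S,LW}: if $u$ is a solution in $P_1$ and $\iint_{P_1}|\nabla u|^2$ is small, then $|\nabla u|\le C$ in $P_{1/2}$. Let $W$ be a smooth harmonic map in $B_1$ with $|\nabla W|\le M$, and let $\|u-W\|_1$ be small depending on $M$. The theorem, applied on small cylinders, bounds $\nabla u$ in $P_{3/4}$. Then $u-W$ solves a linear parabolic system with bounded coefficients, so
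\begin{equation}\label{eq:reg}
\sup_{P_{1/2}}\big(|u-W|+|\nabla(u-W)|\big)\le C(M)\|u-W\|_1 .
\end{equation}
If $\|u-U\|_2\le\ep\ll1$ and $r\ge\ep^{1/d}$, we apply \eqref{eq:reg} on $P_{r/2}(x,t)$ and get $|u-U|+|\nabla(u-U)|\le C\ep r^{-d/2-2}$. Therefore
\begin{equation}\label{eq:con}
\|u-U\|_2\le\ep\ll1\quad\Longrightarrow\quad u\text{ is $\ep^{1/d}$-conical.}
\end{equation}

\subsection{Approximate solutions with a moving singularity.}
Let $\Gamma\subset(0,\infty)$ be the additive semigroup generated by $1$ and the positive $\alpha_i$. It has finitely many elements in each bounded interval. Let $\beta=\min\Gamma\le1$. A \emph{monomial} of degree $\alpha+2j$ is a section $t^jr^\alpha(\log r)^kY(\omega)$ with $\alpha\in\Gamma$, integers $j,k\ge0$ and $Y$ smooth.

A \emph{jet} is a triple $D=(z,\xi,\Omega)$. Here $z$ is a finite sum of monomials, and $\xi(t)\in\R^d$, $\Omega(t)\in\mathfrak{so}(n+1)$ are polynomials vanishing at $t=0$. The term $t^j$ has degree $2j-1$ in $\xi$ and degree $2j$ in $\Omega$. Near $(0,0)$, and for both signs of $t$, we put
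$$\Phi=\sqrt{1-|z|^2}\,U+z,\qquad W_D(x,t)=e^{\Omega(t)}\Phi(x-\xi(t),t),\qquad [D]=z-\xi\cdot\nabla U+\Omega U .$$
In the moving frame, the projected error is
$$F_D=\Pi\big(\partial_t\Phi-\dot\xi\cdot\nabla\Phi+e^{-\Omega}(\partial_te^{\Omega})\Phi-\Delta\Phi-|\nabla\Phi|^2\Phi\big).$$
Since $f_{W_D}\perp W_D$, we have $|f_{W_D}(x+\xi(t),t)|\le2|F_D(x,t)|$ near $(0,0)$.

Taylor's formula expands $r^2F_D$ in monomials, with remainders of arbitrarily high order in $r+\sqrt{|t|}$. The part linear in $D$ is $r^2(\partial_t-\Ls)[D]$. By scaling, each multilinear term has degree equal to the sum of the degrees of its entries. The \emph{precision} of $D$ is the least degree occurring in this expansion. The jet $0$ has infinite precision.

\begin{proposition}[Approximate singular solutions]\label{prop:W}
Let $D$ be a jet.

$(i)$ $W_D$ is tame near $(0,0)$. For small $|t_0|$ and $\rho$, the map $e^{-\Omega(t_0)}W_D(\xi(t_0)+\rho x,t_0+\rho^2t)$ is $\rho^{\beta/8}$-conical.

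$(ii)$ If $D$ has precision $>N$, then $|f_{W_D}|\le C(r+\sqrt{|t|})^N|x-\xi(t)|^{-2}$ near $(0,0)$.

$(iii)$ Let $\sigma>0$ and let $D$ have precision $>\sigma+1$. Let $H$ be a finite combination of fields $H_{ij}$ of degree $\ge\sigma$ with $\alpha_i\ne-\gamma$. For every $N$ there is a jet $\tilde D$ of precision $>N$ such that, for small $\rho$,
$$\|W_{\tilde D}-W_D-H\|_\rho\le C\rho^{\sigma+\beta/2}.$$

If $D$ and $H$ range over bounded subsets of fixed finite dimensional spaces, then so does $\tilde D$, and all the constants are uniform.
\end{proposition}

\begin{proof}
We have $|z|+r|\nabla z|\le Cr^{\beta/2}$, which gives tameness. In the rescaled map of $(i)$, the translation is $O(\rho)$ and the rotation is $I+O(\rho^2)$. Its distance to $U$ is therefore $O(\rho^{\beta/2})$ in $\|\cdot\|_1$, and $O(\rho\eta^{-2}+\rho^{\beta/2}\eta^{-1})$ in $C^1(\{r\ge\eta\})$ when $\eta\gg\rho$. This proves $(i)$. Part $(ii)$ follows from the definition of the precision.

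For $(iii)$, we first show that $r^2(\partial_t-\Ls)$ maps the sums of monomials of a given degree onto themselves. With $s=\log r$,
$$r^2\Ls\big(r^\alpha Z(s,\omega)\big)=r^\alpha\big(\partial_s^2+(2\alpha+d-2)\partial_s+\alpha(\alpha+d-2)-\mathcal S\big)Z .$$
The operator on the right is onto on polynomials in $s$ with smooth coefficients. Indeed, $\alpha(\alpha+d-2)-\mathcal S$ is invertible on the complement of its kernel, and on the kernel we use $2\alpha+d-2\neq0$. This settles $j=0$. The general case follows by induction on $j$, because $r^2\partial_t$ lowers the power of $t$. We fix a linear right inverse which preserves degrees.

Next, $H=[D']$ for a jet $D'$ whose terms have degree $\ge\sigma$. If $\alpha_i>0$, then $H_{ij}$ is itself a sum of monomials. If $\alpha_i\in\{-1,0\}$, then $j\ge1$; the leading term of $H_{ij}$ goes into $\xi$ or $\Omega$ by \eqref{eq:low}, and the other terms are monomials. Since $(\partial_t-\Ls)H=0$, the jet $D+D'$ has precision $\ge\sigma+\beta$.

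We cancel the lowest terms of its error by adding monomials of the same degree to $z$. Each such step raises the precision within the discrete set $\Gamma$. After finitely many steps we obtain $\tilde D$ of precision $>N$, and all the added monomials have degree $\ge\sigma+\beta$. The jet $\tilde D$ depends polynomially on $(D,H)$.

Finally, rescale by $\rho$ and measure a jet by $\sup_{P_2}(|\xi|+|\Omega|+\sum_{k\le3}r^k|\nabla^kz|)$. Up to powers of $|\log\rho|$, the jets $D,\tilde D$ have size $O(\rho^\beta)$, and $\tilde D-D$ has size $O(\rho^\sigma)$. The second derivative of $W$ with respect to the jet, and its gradient, are bounded by $C|x-\xi(t)|^{-3}$, which is square integrable. Taylor's formula gives the estimate.
\end{proof}

\section{Proof of Theorem \ref{thm:1} from the linearization estimate.}\label{sec:3}

The following result is the core of the paper. It is proved in Section \ref{sec:4}.

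\begin{proposition}[Linearization]\label{prop:lin}
Let $u$ be a solution in $P_1$, and let $W$ be a map such that
$$\text{(a)}\ \ W=Q_a\ \text{ for some }a\in\R^m,\qquad\text{or}\qquad\text{(b)}\ \ u\text{ and }W\text{ are tame in }P_1 .$$
Assume that $u$ and $W$ are $\eta$-conical with $\eta\le\frac1{16}$, that $\|u-W\|_1\le\ep$, and that $\|f_W\|_{L^2(P_1)}\le\eta\ep$. Then there is a Jacobi field $J$ in $P_1$ with
$$\|J\|_1\le C\ep,\qquad\|u-W-J\|_{1/2}\le C\sqrt\eta\,\ep,\qquad C=C(d,n).$$
\end{proposition}

We first use case (a) to prove that $u$ is tame. Case (b) is available from then on.

\subsection{There is only one bubble.}

\begin{proposition}\label{prop:one}
There are $\ep_0,C>0$ and $\mu\in(0,2-\gamma)$ such that the following holds. If $u$ is a solution in $P_1$ with $\|u-U\|_1\le\ep\le\ep_0$, then there is $W=RQ_a(\cdot-\xi)$ with $|R-I|+|\xi|+|a|\le C\ep$ such that, for $\lambda=\lambda(a)$,
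\begin{equation}\label{eq:one1}
\|u-W\|_{\rho,(\xi,0)}\le C\ep\rho^\mu\qquad\text{for }\lambda<\rho\le\tfrac12,
\end{equation}
and, for $|x|\le\frac16$ and $-(|x-\xi|+\lambda)^2\le t<0$,
\begin{equation}\label{eq:one2}
|u-W|+(|x-\xi|+\lambda)|\nabla(u-W)|\le C\ep .
\end{equation}
If $a\ne0$, there is no singular point in $\overline B_{1/2}\times\{0\}$. If $a=0$, there is exactly one, namely $(\xi,0)$. In both cases $u$ is tame in $P_{1/12}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Improvement at one scale.} We claim that there are $\vartheta,\ep_1>0$ with the following property. If $|a|\le\ep_1$ and $\|u-Q_a\|_1\le\ep\le\ep_1$, then
\begin{equation}\label{eq:step}
\|u-RQ_{a'}(\cdot-\xi)\|_{\vartheta,(\xi,0)}\le\tfrac12\ep\quad\text{for some }R,\xi,a'\text{ with }|R-I|+|\xi|+|a'-a|\le C\ep .
\end{equation}
Below, $o(1)$ tends to $0$ with $\ep_1$. By \eqref{eq:con}, Proposition \ref{prop:lin}(a) applies at scale $\frac12$. It gives $J$ with $\|J\|_{1/2}\le C\ep$ and $\|u-Q_a-J\|_{1/4}\le o(1)\ep$. Let $\sigma_+$ be the least positive element of $\Sigma$. By Lemma \ref{lem:J} and \eqref{eq:low},
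$$J=br^{-\gamma}-\xi\cdot\nabla U+\Omega U+J',\qquad|b|+|\xi|+|\Omega|\le C\ep,\qquad\|J'\|_\rho\le C\rho^{\sigma_+}\ep .$$
Put $R=e^\Omega$ and $a'=a+b$. Lemma \ref{lem:Q}$(ii)$ gives $\|RQ_{a'}(\cdot-\xi)-Q_a-(J-J')\|_1\le o(1)\ep$. Hence
$$\|u-RQ_{a'}(\cdot-\xi)\|_{2\vartheta}\le\big(C\vartheta^{\sigma_+}+C_\vartheta\,o(1)\big)\ep .$$
We choose first $\vartheta$ and then $\ep_1$ small, and \eqref{eq:step} follows.

\textbf{Step 2: Iteration.} Note that $Q_a^\rho=Q_{\rho^{-\gamma}a}$. Starting from $W_0=U$, Step 1 produces $W_j=R_jQ_{a_j}(\cdot-\xi_j)$ such that $\|u-W_j\|_{\vartheta^j,(\xi_j,0)}\le2^{-j}\ep$ and
$$|R_{j+1}-R_j|+\vartheta^{-j}|\xi_{j+1}-\xi_j|+\vartheta^{-\gamma j}|a_{j+1}-a_j|\le C2^{-j}\ep .$$
We stop at the first index $j_*$ with $|a_{j_*}|>\ep_1\vartheta^{\gamma j_*}$ and put $W=W_{j_*}$. Then $\lambda$ is comparable to $\vartheta^{j_*}$. If we never stop, we put $W=\lim W_j$, and then $a=0$. Summing the increments and using Lemma \ref{lem:Q}$(ii)$, we get $\|W-W_j\|_{\vartheta^j,(\xi_j,0)}\le C2^{-j}\ep$. This gives \eqref{eq:one1} for any $\mu>0$ with $\vartheta^\mu\ge\frac12$.

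\textbf{Step 3: Pointwise bounds.} For $(x,t)$ as in \eqref{eq:one2}, let $\rho=2(|x-\xi|+\lambda)$. Then $P_{\rho/8}(x,t)\subset P_\rho(\xi,0)$, and $|\nabla W|\le C/\rho$ on the smaller cylinder. So \eqref{eq:one2} follows from \eqref{eq:reg}. By \eqref{eq:one2}, and by \eqref{eq:reg} for $|x|\ge\frac16$, a singular point can only be $(\xi,0)$, and only if $a=0$. If $a=0$, this point is singular by \eqref{eq:one1}.

Finally, decrease $\ep_0$ and apply the above in $P_{1/2}(0,t)$ for each $t\in(-\frac34,0)$. By \eqref{eq:one2} and Lemma \ref{lem:Q}$(i)$, we obtain $\zeta(t)$ such that $|x-\zeta(t)||\nabla u(x,t)|\le\sqrt{d-1/2}+C\ep\le\sqrt d$ on $B_{1/12}$.
\end{proof}

\begin{corollary}\label{cor:cpt}
Let $u_k$ be solutions in $P_{L_k}$, with $L_k\to\infty$ and $\|u_k-U\|_{L_k}\to0$. Along a subsequence, either $\nabla u_k\to0$ uniformly on each $P_L$, or there are $a,\xi$ such that $\|u_k-Q_a(\cdot-\xi)\|_L\to0$ for each $L$.
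\end{corollary}

\begin{proof}
Proposition \ref{prop:one} at scale $L_k$ gives bubbles $R_kQ_{a_k}(\cdot-\xi_k)$ with $R_k\to I$. If $|\xi_k|+|a_k|\to\infty$, use \eqref{eq:one2}. Otherwise use \eqref{eq:one1}.
\end{proof}

Corollary \ref{cor:liouville} follows by taking $u_k=u$.

\subsection{From the parabolic scale to the core.}
The next lemma says that the coefficient of $r^{-\gamma}$ determines the bubble. It holds even when this coefficient is far smaller than $u-U$.

\begin{lemma}[Matching]\label{lem:match}
Let $u_k$ be solutions and $W_k$ maps, all tame in $P_1$. Let $\ep_k,\delta_k\to0$ and $\nu\in(0,1]$. Assume that for all $\rho\le1$ the map $W_k^\rho$ is $\delta_k\rho^\nu$-conical, and that its error has $L^2(P_1)$ norm at most $\delta_k\ep_k$. Assume also that
$$(u_k-W_k)/\ep_k\rightharpoonup J\quad\text{weakly for }\|\cdot\|_1 .$$
Then $J$ is a Jacobi field in $P_{1/4}$. If $b=b_J(0)\ne0$ and $\lambda_k=\ep_k^{1/\gamma}$, then $u_k^{\lambda_k}\to Q_b$ and $\nabla u_k^{\lambda_k}\to\nabla Q_b$, uniformly on each $P_L$.
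\end{lemma}

\begin{proof}
Let $v=u_k-W_k$. By \eqref{eq:con}, Proposition \ref{prop:lin}(b) and Lemma \ref{lem:J}$(i)$, the convergence is strong in $P_{1/4}$ and $J$ is a Jacobi field there. We have $\|J-br^{-\gamma}\|_\rho\le C\rho^{-1}=o(\rho^{-\gamma})$. So we can choose $\rho_0=\rho_0(k)\to0$ so slowly that
$$\ep_k\rho_0^{-\gamma}\to0,\qquad\|v-\ep_kbr^{-\gamma}\|_{\rho_0}=o(\ep_k\rho_0^{-\gamma}).$$
For a small $\vartheta$, put $\rho_j=\vartheta^j\rho_0$ and $e_j=\ep_k\rho_j^{-\gamma}$. We construct $b_j\in\R^m$, starting with $b_0=b$, and set
$$g_j=e_j^{-1}\|v-\ep_kb_jr^{-\gamma}\|_{\rho_j}.$$
Thus $g_0\to0$ as $k\to\infty$.

Suppose that $g_j+|b_j-b|\le1$ and that $e_j$ is small. Then $\|v\|_{\rho_j}\le Ce_j$. By \eqref{eq:con}, both maps are $\eta_j$-conical at scale $\rho_j/2$, with $\eta_j=C(e_j+\delta_k\rho_j^\nu)^{1/d}$. Also $\delta_k\ep_k=\delta_k\rho_j^\gamma e_j\le\eta_je_j$. Proposition \ref{prop:lin}(b) gives a Jacobi field $J_j$ with $\|v-J_j\|_{\rho_j/4}\le C\sqrt{\eta_j}\,e_j$.

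Define $\ep_kb_{j+1}=b_{J_j}(0)$. We apply Lemma \ref{lem:J}$(ii)$ with $\sigma=-1$ to $J_j-\ep_kb_jr^{-\gamma}$ and find
$$|b_{j+1}-b_j|\le C(g_j+\sqrt{\eta_j}),\qquad g_{j+1}\le C\vartheta^{\gamma-1}g_j+C_\vartheta\sqrt{\eta_j}.$$
As $\gamma>1$, we may fix $\vartheta$ with $C\vartheta^{\gamma-1}\le\frac12$. The sequences $e_j$ and $\rho_j$ are geometric, so summation gives
$$g_{j+1}+|b_{j+1}-b|\le Cg_0+C(e_j+\delta_k)^{1/(2d)} .$$
For large $k$, the construction therefore continues as long as $e_j$ stays below a fixed constant. Take $\rho_j$ comparable to $L\lambda_k$, so that $e_j$ is comparable to $L^{-\gamma}$. For all large $L$ we obtain
\begin{equation}\label{eq:match}
\limsup_{k\to\infty}\|u_k^{\lambda_k}-U-br^{-\gamma}\|_L\le CL^{-\gamma-\gamma/(2d)} .
\end{equation}

Corollary \ref{cor:cpt} applies to $u_k^{\lambda_k}$, and \eqref{eq:match} excludes its first alternative. So every subsequence has a limit point $Q_a(\cdot-\xi)$, and
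$$\big\|Q_{L^{-\gamma}a}(\cdot-\xi/L)-U-L^{-\gamma}br^{-\gamma}\big\|_1=o(L^{-\gamma})\qquad\text{as }L\to\infty .$$
Lemma \ref{lem:Q}$(ii)$ gives first $\xi=0$, because $\gamma>1$, and then $a=b$. We conclude by \eqref{eq:reg}.
\end{proof}

\subsection{Expansion at the singular point.}
Let $u$ be a tame solution in $P_1$ such that
\begin{equation}\label{eq:M}
\|u-U\|_\rho\le M\rho^\mu\qquad\text{for }\rho\le1 .
\end{equation}
We look for expansions of the form
\begin{equation}\label{eq:exp}
\|u-W_D-c\psi_\ell\|_\rho=O(\rho^\sigma),\qquad D\text{ a jet of precision }>\sigma+1 .
\end{equation}

\begin{proposition}\label{prop:exp}
$(i)$ Either \eqref{eq:exp} holds for some $\ell\ge1$, $c\ne0$ and $\sigma>2\ell-\gamma$, or for every $\sigma$ it holds with $c=0$ and a suitable $D$.

$(ii)$ If \eqref{eq:exp} holds with $c=0$ and some $\sigma>2-\gamma$, then $(i)$ holds with $\ell\ge2$ in the first alternative.

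$(iii)$ There is $\sigma_1>2-\gamma$, independent of $u$, such that \eqref{eq:exp} holds with $\ell=1$, $\sigma=\sigma_1$ and some $c\in\R^m$, possibly zero. For fixed $M$, the pair $(D,c)$ lies in a bounded subset of a fixed finite dimensional space, and the estimate is uniform in $u$.
\end{proposition}

\begin{proof}
Let $2\delta=\min(\frac\mu{2d},\frac\beta8)$. Suppose that \eqref{eq:exp} holds with $c=0$ and some $\sigma>0$. This is the case for $\sigma=\mu$ and $D=0$. Choose $\sigma'\in(\sigma+\frac\delta2,\sigma+\delta)\setminus\Sigma$, and let $v=u-W_D$.

For small $\rho$, the maps $u^\rho$ and $W_D^\rho$ are tame and $\rho^{2\delta}$-conical, and the error of $W_D^\rho$ is $O(\rho^{\sigma+1})$ in $L^2(P_1)$. Proposition \ref{prop:lin}(b) gives Jacobi fields $J_\rho$ in $P_\rho$, for small dyadic $\rho$, such that
$$\|v-J_\rho\|_\rho+\|J_\rho-J_{2\rho}\|_\rho\le C\rho^{\sigma'} .$$
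The coefficients of degree $s<\sigma'$ of $J_\rho-J_{2\rho}$ are $O(\rho^{\sigma'-s})$. Hence $\Tc_{\sigma'}J_\rho$ has a limit $H$ as $\rho\to0$, and $\|H-\Tc_{\sigma'}J_\rho\|_\rho\le C\rho^{\sigma'}$. Let $\sigma''$ be the first element of $\Sigma$ above $\sigma'$. We write $J_\rho$ as a telescoping sum and apply Lemma \ref{lem:J}$(ii)$ to each term:
$$\|J_\rho-\Tc_{\sigma'}J_\rho\|_\rho\le C\rho^{\sigma''}+C\sum_{j\ge0}2^{-j\sigma''}(2^j\rho)^{\sigma'}\le C\rho^{\sigma'} .$$
Thus $\|v-H\|_\rho=O(\rho^{\sigma'})$. Since $\|v\|_\rho=O(\rho^\sigma)$, the degrees in $H$ lie in $[\sigma,\sigma')$.

This interval contains at most one number $2\ell-\gamma$. So $H=H_0+c\psi_\ell$, where $H_0$ is as in Proposition \ref{prop:W}$(iii)$ and $c$ may vanish. That proposition absorbs $H_0$ and gives \eqref{eq:exp} with $\sigma'$ in place of $\sigma$. If $c\ne0$ we stop, and otherwise we repeat the step. This proves $(i)$ and $(ii)$.

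The exponents can be chosen independently of $u$, and they exceed $2-\gamma$ after a fixed number of steps. Each step has uniform constants, which proves $(iii)$.
\end{proof}

\subsection{Conclusion of Theorem \ref{thm:1}.}\label{sec:concl}
Proposition \ref{prop:one} applies, and $a=0$ because $\nabla u$ is unbounded. This gives $x_0$, $R$ and \eqref{eq:tangent}. We normalize $x_0=0$, $T=0$, $R=I$. After a fixed dilation, $u$ is tame in $P_1$ and satisfies \eqref{eq:M}.

For small $t<0$, apply Proposition \ref{prop:one} in $P_\rho(0,t)$ with $\rho=6\sqrt{|t|}$. We obtain a rotation tending to $I$ and parameters with $|\xi(t)|+\lambda(t)=o(\sqrt{|t|})$. Here $a(t)\ne0$, since $u$ is smooth at time $t$. Estimate \eqref{eq:one2} gives \eqref{eq:profile} for $|x|\le\sqrt{|t|}$. For $|x|\ge\sqrt{|t|}$, it follows from \eqref{eq:M} and \eqref{eq:reg}, because both $u$ and the bubble are then close to $U$.

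Suppose that \eqref{eq:exp} holds with $c\ne0$, $\sigma>2\ell-\gamma$ and $D=(z,\xi_D,\Omega)$. Let $t_k\uparrow0$, $\rho_k=\sqrt{|t_k|}$ and $\ep_k=\rho_k^{2\ell-\gamma}$. Put
$$(u_k,W_k)(x,t)=e^{-\Omega(t_k)}(u,W_D)\big(\xi_D(t_k)+\rho_kx,\ t_k+\rho_k^2t\big).$$
Then $(u_k-W_k)/\ep_k\to J=c\psi_\ell(x,t-1)$, and $b_J(0)=c$. The other hypotheses of Lemma \ref{lem:match} follow from Proposition \ref{prop:W}$(i)$ and $(ii)$. Since $\rho_k\ep_k^{1/\gamma}=|t_k|^{\ell/\gamma}$, we obtain
$$u\big(\xi_D(t)+|t|^{\ell/\gamma}x,\ t\big)\to Q_c(x)\quad\text{locally uniformly as }t\uparrow0 .$$
We compare with \eqref{eq:profile} and use Lemma \ref{lem:Q}$(iii)$. This gives $a(t)=(c+o(1))|t|^\ell$ and $|\xi(t)-\xi_D(t)|=o(\lambda(t))$, which is alternative $(i)$.

Otherwise \eqref{eq:exp} holds with $c=0$ for every $\sigma$. Fix $N\ge1$, and put $\rho=|t|^N$ and $X=(\xi_D(t),t)$. If $\sigma$ is large enough, then
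$$\|u-W_D\|_{\rho,X}\le C\rho^{-d/2-1}|t|^{\sigma/2}\to0 .$$
By Proposition \ref{prop:W}$(i)$, the quantity $\rho\sup_{P_\rho(X)}|\nabla u|$ is then bounded below. If $\lambda(t)\ge\rho$, estimate \eqref{eq:one2} gives $|\nabla u|\le C/\lambda(t)$ in $P_\rho(X)$. Hence $\lambda(t)\le C|t|^N$, which is alternative $(ii)$. \qed

\section{The linearization estimate.}\label{sec:4}

We now prove Proposition \ref{prop:lin}. Put $v=u-W$, $f=f_W$, $p=|\nabla W|^2$ and $q=|\nabla u|^2$. Then
\begin{equation}\label{eq:v}
\partial_tv-\Delta v=qu-pW-f,\qquad v\cdot u=-v\cdot W=\tfrac12|v|^2 .
\end{equation}

\subsection{Control of the core.}

\begin{lemma}\label{lem:core}
In both cases (a) and (b), we have for $\theta\le\frac14$
$$\int_{-1/4}^0\int_{B_\theta}e(v)\le C\int_{-1/2}^0\int_{B_{2\theta}\setminus B_\theta}e(v)+C\theta^2\iint_{P_1}\big(e(v)+|f|^2\big).$$
\end{lemma}

No smallness is needed here.

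\begin{proof}
Let $\chi=\chi_\theta$ and $\mathcal A(t)=\int_{B_{2\theta}\setminus B_\theta}e(v)$. It suffices to find $G(t)$ with $0\le G\le C\int_{B_1}e(v)$ and
\begin{equation}\label{eq:G}
\int e(\chi v)\le-C\theta^2G'+C\mathcal A+C\theta^2\int_{B_1}|f|^2 .
\end{equation}
Indeed, we then multiply by a cutoff in time, equal to $0$ for $t\le-\frac12$ and to $1$ for $t\ge-\frac14$, and integrate.

\textbf{Case (a): The twisted virial identity.} Here $f=0$ and $\partial_tv-(\Delta+p)v=(q-p)u$. Define the antisymmetric matrix
\begin{equation}\label{eq:A}
A=\phi\,(\omega\otimes\hat a-\hat a\otimes\omega),
\end{equation}
with $A=0$ if $a=0$. Then $AW=\phi(\mathsf c\,\omega-\mathsf s\,\hat a)=\Lambda W$. Hence both
$$\partial_tv=\partial_tu\qquad\text{and}\qquad(\Lambda-A)v=\Lambda u-Au$$
are orthogonal to $u$, and both annihilate the term $(q-p)u$.

Let $G=\int(|\nabla(\chi v)|^2-p|\chi v|^2)$. It is nonnegative by \eqref{eq:hardy} and Lemma \ref{lem:Q}$(i)$. The first multiplier gives
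\begin{equation}\label{eq:energy}
G'=-2\int|\chi\partial_tv|^2-2\int\chi\partial_tv\cdot(2\nabla\chi\cdot\nabla v+v\Delta\chi).
\end{equation}
Therefore $\int|\chi\partial_tv|^2\le-G'+C\theta^{-2}\mathcal A$.

For the second multiplier we use Lemma \ref{lem:coer}, which gives
$$\int e(\chi v)\le C\int(\Delta+p)(\chi v)\cdot(\Lambda-A)(\chi v).$$
The terms containing a derivative of $\chi$ are $O(\mathcal A)$, after one integration by parts in $\int\chi(\Lambda\chi)\,v\cdot\Delta v$. The remaining term is
$$\int\chi^2(\Delta+p)v\cdot(\Lambda-A)v=\int\chi^2\partial_tv\cdot(\Lambda-A)v\le C\theta\,\|\chi\partial_tv\|_{L^2}\Big(\int e(\chi v)+\mathcal A\Big)^{1/2}.$$
Thus $\int e(\chi v)\le C\theta^2\int|\chi\partial_tv|^2+C\mathcal A$, and \eqref{eq:G} follows.

\textbf{Case (b): The $L^2$ estimate.} By \eqref{eq:v}, $v\cdot(\partial_tv-\Delta v)=\frac{p+q}2|v|^2-f\cdot v$. For later use, let $\chi$ be any weight, and assume that on its support each of $p,q$ is at most $d|x-\zeta|^{-2}+K$, with its own center $\zeta(t)$. Then \eqref{eq:hardy} gives
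\begin{equation}\label{eq:L2}
\frac12\frac d{dt}\int|\chi v|^2+\frac1{d+1}\int|\nabla(\chi v)|^2\le\int\big(|\nabla\chi|^2+K\chi^2\big)|v|^2+\int\chi^2|f||v| .
\end{equation}
With $\chi=\chi_\theta$ and $K=0$, this implies \eqref{eq:G} for $G=\theta^{-2}\int|\chi v|^2$.
\end{proof}

\subsection{Conclusion of Proposition \ref{prop:lin}.}
Let $g=v\cdot U$. By \eqref{eq:v}, $g=v\cdot(U-\frac12(u+W))$. So $|g|+|\nabla g|\le C\eta(|v|+|\nabla v|)$ for $r\ge\eta$. Since $\Pi\Delta(gU)=2\nabla g\cdot\nabla U$, equation \eqref{eq:v} gives
\begin{equation}\label{eq:Piv}
(\partial_t-\Ls)\Pi v=\Pi\big[(q-V)v+(q-p)(W-U)-f\big]+2\nabla g\cdot\nabla U .
\end{equation}
For $r\ge\eta$ we have $|q-V|\le C\eta/r$ and $|q-p|\le C|\nabla v|/r$. The right side of \eqref{eq:Piv} is thus bounded there by $C\eta r^{-1}\sqrt{e(v)}+|f|$.

Let $z=(1-\chi_\eta)\Pi v$ and $F=(\partial_t-\Ls)z$. The commutator with the cutoff is supported in $\eta\le r\le2\eta$ and is bounded by $Cr^{-1}\sqrt{e(v)}$. Hence
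$$\|rF\|_{L^2(P_1)}\le C\ep,\qquad\|r^2F\|_{L^2(P_1)}\le C\eta\ep .$$
Let $y$ be the section solving $(\partial_t-\Ls)y=F$ with zero data on the parabolic boundary of $P_1$. Testing with $y$ gives $\|y\|_1\le C\ep$. So $J=z-y$ is a Jacobi field with $\|J\|_1\le C\ep$. Testing with $r^2y$ gives
$$\frac12\frac d{dt}\int|ry|^2+\int|\nabla(ry)|^2-d\int|y|^2=\int r^2F\cdot y .$$
By \eqref{eq:hardy}, it follows that $\iint r^2e(y)\le C\eta^2\ep^2$.

Take $\theta=\sqrt\eta\ge2\eta$. For $r\ge\theta$ we have $v-J=y+gU$, and so
$$\iint_{P_1\cap\{r\ge\theta\}}e(v-J)\le C\eta^2\theta^{-2}\ep^2=C\eta\ep^2 .$$
Lemma \ref{lem:J}$(i)$ gives $\int_{-1/2}^0\int_{B_{2\theta}}e(J)\le C\eta\ep^2$. These two estimates bound the annular term in Lemma \ref{lem:core}, and we get $\int_{-1/4}^0\int_{B_\theta}e(v)\le C\eta\ep^2$. Adding the three bounds, we obtain $\|v-J\|_{1/2}^2\le C\eta\ep^2$. \qed

\section{Stability and genericity.}\label{sec:5}

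We use the standard local theory for semilinear parabolic systems. The lifespan is lower semicontinuous on $\mathcal X$, and $\|\nabla u(t)\|_\infty\to\infty$ at a finite lifespan. On compact subintervals of $[0,T)$ the solution is bounded in $W^{2,\infty}$, and it depends in a $C^1$ way on $u_0$ with values in $W^{1,\infty}$.

Throughout, $u_0\in\Ec$ is normalized so that $x_0=0$ and $R=I$. We write $\chi_*=e^{-\sqrt{1+r^2}}$.

\subsection{Nearby solutions stay near the equator map.}

\begin{lemma}\label{lem:pers}
For every $\ep\in(0,\ep_0]$ and every sufficiently small $\rho$, there are $\tau,K>0$ and a neighborhood of $u_0$ such that every solution $u'$ starting there, with lifespan $T'$, has the following properties for $|t-T|\le\tau$.
\begin{itemize}
\item If $t\le T'$, then $\|u'-U\|_{\rho,(0,t)}\le\ep$.
\item For $t<T'$, the map $u'$ is tame in $B_{\rho/12}$, and $|\nabla u'|^2\le K$ outside $B_{\rho/12}$.
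\end{itemize}
\end{lemma}

\begin{proof}
Let $v=u'(\rho x,T+\rho^2t)-U$ and $N(t)=\int(|\nabla(\chi_*v)|^2+(1-V)|\chi_*v|^2)$. By \eqref{eq:hardy}, $N$ is comparable to $\|\chi_*v\|_{H^1}^2$. Identity \eqref{eq:energy}, with $W=U$ and $\chi=\chi_*$, gives $N'\le CN$. For $u'=u$, we have $N(-2)\to0$ as $\rho\to0$, by \eqref{eq:profile} and the bound on $\nabla u$ away from $0$. Continuous dependence and Gronwall's lemma give the first assertion. Tameness then follows from Proposition \ref{prop:one}.

Let $G_s$ be the heat kernel. Struwe's monotonicity formula \cite{S} states that
$$s\mapsto s\,\big(G_s*|\nabla u(t_0-s)|^2\big)(x)$$
is nondecreasing. In particular $\int_{B_1(x)}|\nabla u(t)|^2$ is bounded for $x\in\R^d$ and $t<T$. Since $\nabla u$ is bounded for $|x|\ge\rho/24$, we deduce that
$$\sup\big\{s\,(G_s*|\nabla u(T-2\tau)|^2)(x):\ s\le4\tau,\ |x|\ge\rho/12\big\}\to0\quad\text{as }\tau\to0 .$$
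Fix $\tau$ small. The same quantity is small for nearby solutions $u'$. Monotonicity with $t_0=t+\tau$ shows that $\tau^{-d/2}\iint_{P_{\sqrt\tau}(x,t)}|\nabla u'|^2$ is small for $|x|\ge\rho/12$. The last assertion follows by $\ep$-regularity.
\end{proof}

Theorem \ref{thm:2}$(i)$ follows by applying Theorem \ref{thm:1} in $P_\rho(0,T')$.

\subsection{Stability of the first rate.}
Let $m=1$, $u_0\in\Ec_1$, and let $u_0^k\to u_0$ have solutions $u^k$ with lifespans $T_k$. We shift time so that $T=0$. By Proposition \ref{prop:exp} and Section \ref{sec:concl}, $u$ satisfies \eqref{eq:exp} with $\ell=1$, $c\ne0$ and $\sigma>2-\gamma$.

\textbf{Step 1: $T_k\to0$.} Suppose that $T_k>\tau>0$ along a subsequence. After decreasing $\tau$, we find $\rho_0$ such that $W_D$ and all the $u^k$ are tame in $B_{2\rho_0}\times[-\tau,\tau]$. For $\rho_k\to0$, put
$$v_k=\rho_k^{\gamma-2}(u^k-W_D)^{\rho_k},\qquad\chi=\chi_*\,\chi_{\rho_0/\rho_k}.$$
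Recall that $\|u-W_D\|_\rho\le C\rho^{2-\gamma}$ for all small $\rho$. If $\rho_k\to0$ slowly enough, then $\int_{-3}^{-2}\int|\chi v_k|^2\le C$, and $v_k\to c\psi_1$ in $L^2_{loc}(\{t<0\})$.

We apply \eqref{eq:L2}. The terms due to the compactly supported cutoff are exponentially small. The normalized error, multiplied by $\chi$, tends to $0$ in $L^2$ by Proposition \ref{prop:W}$(ii)$. So $v_k$ is bounded in $L^2_tH^1_x(B_2\times(-2,1))$. Let $J$ be a weak limit.

Lemma \ref{lem:match} applies with any top time $s\in[-\frac12,\frac12]$, after recentering and rotating as in Proposition \ref{prop:W}$(i)$. These corrections tend to the identity, so they do not change $J$. Hence $J$ is a Jacobi field in $B_{1/4}\times(-\frac12,\frac12)$. The function $b_J$ is smooth and equals $-ct$ for $t<0$. So $b_J(s)$ and $b_J(-s)$ have opposite signs for some small $s>0$. Let $w^k$ be the last component of $u^k$. By Lemma \ref{lem:match}, near the origin $w^k$ takes a value close to $1$ at one of the times $\pm s\rho_k^2$, and a value close to $-1$ at the other.

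On the other hand, apply Lemma \ref{lem:pers} with a small fixed $\ep$, and then \eqref{eq:one2}. There are a fixed ball $B$ about $0$ and a fixed time interval about $0$ on which each $u^k(t)$ is within $\frac1{10}$ of a bubble $Q_a(\cdot-\xi)$, with $a\ne0$ and $\xi\in B$. The last component of such a bubble has the sign of $a$, and has modulus $1$ at $\xi$. Therefore
$$\big|\sup_Bw^k(t)+\inf_Bw^k(t)\big|\ge\tfrac45 .$$
The sum is continuous in $t$ and has opposite signs at $\pm s\rho_k^2$. This is a contradiction.

\textbf{Step 2: The order is $1$.} By Step 1 and Theorem \ref{thm:2}$(i)$, $u_0^k\in\Ec$ for large $k$. By Lemma \ref{lem:pers} and Proposition \ref{prop:one}, the singular points satisfy $x_k\to0$, and we can choose the rotations so that $R_k\to I$. Moreover, the maps $R_k^{-1}u^k(x_k+x,T_k+t)$ are tame and satisfy \eqref{eq:M} on a fixed cylinder, with a fixed $M$.

Proposition \ref{prop:exp}$(iii)$ gives pairs $(D_k,c_k)$. For any limit point $(D',c')$, Fatou's lemma shows that $u$ satisfies \eqref{eq:exp} with $D'$, $c'\psi_1$ and $\sigma_1$. If $c'=0$, then $u$ has order at least $2$ by Proposition \ref{prop:exp}$(ii)$, which is false. So $c'\ne0$, and Section \ref{sec:concl} gives $c'=c$. Hence $c_k\to c\neq0$. By Section \ref{sec:concl} again, $u^k$ has order $1$ with constant $c_k$. This proves Theorem \ref{thm:2}$(ii)$.

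\subsection{The other regimes are nongeneric.}
Let $(\mathsf p,s)=(1,\frac32)$ if $n=d$, and $(\mathsf p,s)=(2,\frac23)$ if $n>d$. In both cases $\mathsf p\le m$ and $\mathsf ps>1$. For an open interval $I\subset(0,\infty)$ with rational endpoints, set
$$\Bc_I=\big\{u_0\in\mathcal X:\ T\in I,\ \ \|\nabla u(t)\|_\infty^\gamma\ge(T-t)^{-s}\text{ for all }t\in I\text{ with }t<T\big\}.$$
Let $u_0\in\Ec_\ell$ with $\ell>s$. By Theorem \ref{thm:1}, $u_0\in\Bc_I$ for all short $I\ni T$. We show that for one of these intervals $u_0$ is not an interior point of $\overline{\Bc_I}$. Then $u_0$ lies in the meagre set $\bigcup_I\partial\overline{\Bc_I}$, and Theorem \ref{thm:2}$(iii)$ follows. Suppose that this fails.

\textbf{Step 1: Choice of perturbations.} Choose $\rho_k\to0$ such that Lemma \ref{lem:pers} applies with $\ep=1/k$ and $\rho=4\rho_k$, and let $\tau_k$ be the corresponding time. Let $t_k=T-4\rho_k^2$. Let $I_k\ni T$ have length at most $\min(\tau_k,\rho_k^2/k)$.

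The linearized flow along $u$, from time $0$ to time $t_k$, has dense range in the space of $L^2$ fields tangent along $u(t_k)$. Indeed, a field orthogonal to the range is the final value of a solution $Y$ of the adjoint equation with $Y(0)=0$. This solution satisfies $|\partial_tY+\Delta Y|\le C(|Y|+|\nabla Y|)$, and an energy class solution of this inequality which vanishes at time $0$ is zero by backward uniqueness \cite{LM}.

Fix a subspace $E\subset\R^m$ of dimension $\mathsf p$. Since $u(\rho_kx,t_k)\to U$ almost everywhere, we can choose a linear map $b\mapsto\varphi_b$ from $E$ to compactly supported $W^{2,\infty}$ tangent fields along $u_0$, whose linearized evolutions $Z_b$ satisfy
$$\big\|\chi_*\big(Z_b(\rho_k\cdot,t_k)-br^{-\gamma}\big)\big\|_{L^2}\le o(1)|b|\qquad\text{as }k\to\infty .$$
Let $u^b$ be the solution with data $(u_0+\varphi_b)/|u_0+\varphi_b|$. Choose $\kappa_k\le1/k$ so small that the following hold for $|b|,|b'|\le\kappa_k$.
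\begin{itemize}
\item The data are within $1/k$ of $u_0$. They lie in the interior of $\overline{\Bc_{I_k}}$ and of the neighborhood from Lemma \ref{lem:pers}.
\item $\|u^b(t)-u(t)\|_{W^{1,\infty}}<1/k$ for $t\le T-\rho_k^2/k$.
\item $\|u^b(t_k)-u^{b'}(t_k)-Z_{b-b'}(t_k)\|_\infty<|b-b'|/k$ if $b\ne b'$.
\end{itemize}

Take $N^{\mathsf p}+1$ values of $b$ at mutual distances at least $\kappa_k/(CN)$. Replace each of the corresponding data by an element of $\Bc_{I_k}$, so close that the three properties persist. Two of the resulting solutions, which we call $W^k$ and $u^k$, have lifespans $T_k\le T_k'\le T_k+N^{-\mathsf p}$. Let $b_k$ be the parameter of $u^k$ minus that of $W^k$. Since $\mathsf ps>1$, we can take $N$ so large that
\begin{equation}\label{eq:gap}
(T_k'-T_k)^s\le\rho_k^\gamma|b_k|/k .
\end{equation}

\textbf{Step 2: Separation of the blowup times.} We may assume that $b_k/|b_k|\to b$. Put
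$$v_k=|b_k|^{-1}(u^k-W^k)(\rho_kx,T+\rho_k^2t).$$
One fixed application of Lemma \ref{lem:pers} gives the gradient bounds needed for \eqref{eq:L2} with $\chi=\chi_*$. So $\chi_*v_k$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, from $t=-4$ up to $t=(T_k-T)/\rho_k^2=o(1)$. We pass to the limit in \eqref{eq:Piv} away from $x=0$. Any weak limit of $v_k$ is a Jacobi field on $\R^d\times(-4,0)$ with initial value $br^{-\gamma}$. By the linear energy estimate with weight $\chi_*$, it equals $br^{-\gamma}$.

By Lemma \ref{lem:pers} and Proposition \ref{prop:one}, $W^k$ has a singular point $(x_k,T_k)$ with $x_k=o(\rho_k)$, and there are $R_k\to I$ such that
$$\|W^k-R_kU(\cdot-x_k)\|_{\rho\rho_k,(x_k,T_k)}\le C\rho^\mu/k\qquad\text{for }\rho\le2 .$$
In view of \eqref{eq:con}, Lemma \ref{lem:match} applies to the pair $(u^k,W^k)$, rescaled about $(x_k,T_k)$, with $\ep_k=|b_k|$. Thus, at the scale $\rho_k|b_k|^{1/\gamma}$, the map $u^k$ converges to $Q_b$ together with its gradient.

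Since $\nabla Q_b(0)\ne0$, the centers $\zeta(t)$ in the tameness bound stay bounded at this scale. The gradient is then controlled by this convergence near $x_k$, and by Lemma \ref{lem:pers} elsewhere. For $t<T_k$ close to $T_k$ we get
$$\|\nabla u^k(t)\|_\infty^\gamma\le C\rho_k^{-\gamma}|b_k|^{-1}.$$
The data of $u^k$ lie in $\Bc_{I_k}$. Letting $t\uparrow T_k$, we conclude that $(T_k'-T_k)^s\ge\rho_k^\gamma|b_k|/C$. This contradicts \eqref{eq:gap}.

\subsection{The corotational examples.}
It remains to prove Theorem \ref{thm:2}$(iv)$. In the notation of \cite{GIN}, the angle is $h=(\tilde Q_b+q)(y)$ with $y=r/\lambda$, and $b_1\to0$ is comparable to $\lambda^2/(T-t)$. When $r/\sqrt{T-t}$ stays in a compact subset of $(0,\infty)$, the variable $y$ is comparable to $b_1^{-1/2}$. In this region the construction of $\tilde Q_b$, together with Definition 3.2 and Lemma B.1 of \cite{GIN}, gives
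$$\big|\tilde Q_b-\tfrac\pi2\big|\le Cb_1^{\gamma/2},\qquad|q|^2\le Cy^{4\Bbbk-d}\mathscr E_{2\Bbbk}\le Cb_1^{\gamma}.$$
So $h\to\frac\pi2$ there.

Since $h$ is bounded, interior estimates for \eqref{eq:corot} give $|\nabla u|\le C(1+1/r)$ away from the initial time, and $u(t)\in\mathcal X$ for $t>0$. By interpolation and dominated convergence, $\|u-U\|_{\rho,(0,T)}\to0$. Hence $u(t)\in\Ec$. Finally $q\to0$ locally uniformly in $y$, so Lemma \ref{lem:Q}$(iii)$ identifies the scale in Theorem \ref{thm:1} with that of \cite{GIN}. The order is therefore $\ell$. \qed

\appendix
\section{Coercivity of the virial form.}

\begin{lemma}\label{lem:coer}
Let $p=|\nabla Q_a|^2$ and let $A$ be given by \eqref{eq:A}. For every compactly supported $z\in H^2(\R^d;\R^{n+1})$,
$$\mathcal V(z):=\int(\Delta z+pz)\cdot(\Lambda z-Az)\ge c(d)\int e(z),\qquad c(d)>0 .$$
\end{lemma}

\begin{proof}
Let $g=r^2p=\phi^2+(d-1)\mathsf s^2$. For $a=0$ we read $\phi=\mathsf c=0$ and $\mathsf s=1$. Integrating by parts and using the antisymmetry of $A$, we find
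$$\mathcal V(z)=\frac{d-2}2\int|\nabla z|^2-\frac12\int\big((d-2)g+\Lambda g\big)\frac{|z|^2}{r^2}+\sum_i\int\partial_iz\cdot(\partial_iA)z .$$
By \eqref{eq:ode},
$$(d-2)g+\Lambda g=(d-1)(d-2)-\big[(d-1)(d-2)\mathsf c^2+(d-2)\phi^2-4(d-1)\mathsf s\mathsf c\phi\big].$$
The bracket is nonnegative, because $(d-2)^2\ge4(d-1)$.

Put $\nabla'_iz=\partial_iz+\frac{d-2}2\frac{x_i}{r^2}z$. Then
$$\int|\nabla z|^2=\int|\nabla'z|^2+\frac{(d-2)^2}4\int\frac{|z|^2}{r^2}.$$
Since $(d-2)^2/4-(d-1)\ge2$, the first two terms of $\mathcal V(z)$ add up to at least
$$\frac{d-2}2\int|\nabla'z|^2+(d-2)\int\frac{|z|^2}{r^2}.$$

In the third term we may replace $\partial_iz$ by $\nabla_i'z$, because $z\cdot(\partial_iA)z=0$. The radial derivative of $A$ has operator norm $|\Lambda\phi|/r$, and each of the $d-1$ angular derivatives has operator norm $\phi/r$. By \eqref{eq:phi},
$$r^2\sum_i|(\partial_iA)z|^2\le\big((\Lambda\phi)^2+(d-1)\phi^2\big)|z|^2\le\frac{d^2-1}4|z|^2\le\frac{(d-2)^2}2|z|^2 .$$
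Young's inequality now gives
$$\mathcal V(z)\ge\frac{d-2}4\int|\nabla'z|^2+\frac{d-2}2\int\frac{|z|^2}{r^2},$$
which proves the lemma.
\end{proof}

\section{Proof of Lemma \ref{lem:J}.}\label{app:B}

The form of $-\Ls$ is symmetric, coercive and independent of time. The usual energy estimates therefore give the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\|J\|_{\rho,(0,t)}^2\le C\rho^{-d-2}\iint_{P_{2\rho}(0,t)}|J|^2 .
\end{equation}
They also show that each $\partial_t^kJ$ is a Jacobi field, with bounded norm on smaller cylinders.

Let $\alpha$ be one of the exponents, and suppose that $J$ has only components with $\alpha_i\ge\alpha$. Then $g=r^{-\alpha}\|J(r\,\cdot,t)\|_{L^2(\Sb^{d-1})}$ is a finite energy subsolution of
\begin{equation}\label{eq:rad}
\partial_tg=\partial_r^2g+\frac{d'-1}r\partial_rg,\qquad d'=d+2\alpha>2 .
\end{equation}
The measure $r^{d'-1}dr$ satisfies the Sobolev inequality of dimension $d'$, so Moser's iteration bounds $g$. Thus
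\begin{equation}\label{eq:moser}
\|J(r\,\cdot,t)\|_{L^2(\Sb^{d-1})}\le C_\alpha r^\alpha\qquad\text{in }P_{4/5}.
\end{equation}
Taking $\alpha=-\gamma$ and using \eqref{eq:cacc}, we get $\int_{-1/2}^0\int_{B_\theta}e(J)\le C\theta^{d-2-2\gamma}\le C\theta^2$. Together with interior regularity away from $x=0$, this gives compactness and proves $(i)$.

Now let $g=r^{-\alpha_i}\langle J,Y_i\rangle_{L^2(\Sb^{d-1})}$. It solves \eqref{eq:rad} with $\alpha=\alpha_i$. All its time derivatives are bounded on smaller cylinders, by \eqref{eq:moser} applied to the components of $\partial_t^kJ$. Since $g$ is bounded, integration of \eqref{eq:rad} gives
$$g(r,t)=g(0,t)+\int_0^rs^{1-d'}\int_0^s\varsigma^{d'-1}\partial_tg(\varsigma,t)\,d\varsigma\,ds,$$
and $g(0,\cdot)$ is smooth up to $t=0$. This proves $(iii)$.

We iterate this identity and expand $g(0,t)$ at $t=0$. For every $N$, the function $g$ is then a sum of radial heat polynomials with bounded coefficients, up to $O((r^2+|t|)^N)$. We use this for the finitely many $i$ with $\alpha_i<\sigma$, and we apply \eqref{eq:moser} to the sum of the other components. This bounds the $L^2$ mean of $J-\Tc_\sigma J$ on $P_{2\rho}$ by $C\rho^\sigma$. Part $(ii)$ follows from \eqref{eq:cacc}. \qed

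\end{document}
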